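\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{{\sf T}}
\newcommand{\cEHZ}{c_{\mathrm{EHZ}}}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Approximating the EHZ capacity: the optimal exponent is $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine how well the Ekeland-Hofer-Zehnder capacity of a
$2n$-dimensional polytope, given by linear inequalities, can be
approximated in polynomial time. A semidefinite program achieves the
factor $O(n^{2/3}\log^{4/3} n)$. Under the randomized exponential time
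hypothesis no polynomial time algorithm achieves the factor
$n^{2/3-\varepsilon}$, even for Lagrangian products.
\end{abstract}

\maketitle

\section{Introduction}

The Ekeland-Hofer-Zehnder capacity $\cEHZ$ of a convex body in
$\R^{2n}$ is the least action of a closed characteristic on its
boundary; see Hofer, Zehnder~\cite{HZ}. For polytopes it is the value
of a finite optimization problem. Let
$P=P(B,c)=\{x\in\R^{2n}: Bx\le c\}$ be a $2n$-dimensional polytope
whose facets correspond to the rows $b_1,\ldots,b_k$ of $B$, and put
\[
  \Lambda=\{\beta\in\R^k_+ : B^\T\beta=0,\ c^\T\beta=1\}.
\]
Haim-Kislev~\cite{HK} proved that
\begin{equation}\label{eq:HK}
  \frac{1}{2\,\cEHZ(P)}
  =\max_{\sigma\in\mathfrak S_k,\ \beta\in\Lambda}\
  \sum_{1\le j<i\le k}\beta_{\sigma(i)}\beta_{\sigma(j)}\,
  \omega(b_{\sigma(i)},b_{\sigma(j)}),
\end{equation}
where $\omega(u,v)=u^\T Jv$ and
$J=\left[\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\right]$.

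Leipold, Vallentin~\cite{LV} deduced from~\eqref{eq:HK} that computing
$\cEHZ$ exactly is NP-hard. Their reduction leaves open whether the
capacity can be approximated, say within a factor of two. Krupp~\cite{Kr}
computed bounds for $\cEHZ$ by optimization methods. As for guarantees,
the John ellipsoid gives the factor $O(n^2)$, see Viterbo~\cite{Vi}, and
for centrally symmetric polytopes a theorem of Gluskin,
Ostrover~\cite{GO} gives the factor $4$. In this paper we find the
optimal exponent for general polytopes.

We say that an algorithm \emph{approximates} $\cEHZ$ \emph{within the
factor} $\alpha$ if, given rational $B$ and $c$, it returns a number
$\gamma$ with $\gamma\le\cEHZ(P(B,c))\le\alpha\gamma$. Running time is
measured in the encoding length of $(B,c)$. A \emph{Lagrangian product}
is a polytope $P_1\times P_2\subseteq\R^n\times\R^n$.

\begin{theorem}\label{thm:main}\leavevmode
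\begin{enumerate}
\item[(a)] There is a deterministic polynomial time algorithm which
approximates the EHZ capacity of $2n$-dimensional polytopes within the
factor $O(n^{2/3}\log^{4/3}(2n))$.
\item[(b)] Assume the randomized exponential time hypothesis and let
$\varepsilon>0$. Then no randomized polynomial time algorithm
approximates the EHZ capacity of $2n$-dimensional polytopes within the
factor $O(n^{2/3-\varepsilon})$. This holds even for Lagrangian products.
\end{enumerate}
\end{theorem}

The factor in (a) does not depend on the number of facets. The proof
gives both parts for every normalized symplectic capacity which is at
least $\cEHZ$, in particular for the cylindrical capacity. The
polytopes used in (b) have superpolynomially many facets in terms of
$n$. We do not know whether (b) follows from
$\mathrm P\ne\mathrm{NP}$ alone.

\subsection{Notation and the complexity assumption}

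We write $|\cdot|$ for the Euclidean norm and $[N]=\{1,\ldots,N\}$. The
\emph{absolute convex hull} of a set $X$ is the convex hull of
$X\cup -X$. Randomized algorithms have to succeed with probability at
least $2/3$.

The \emph{randomized exponential time hypothesis} says that there is a
constant $\delta>0$ such that no randomized algorithm decides 3-SAT with
$m$ variables in time $O(2^{\delta m})$. An instance of \emph{1-in-3
SAT of size $m$} is a system of at most $m$ equations $z_i+z_j+z_l=1$ in
at most $m$ variables $z_i\in\{0,1\}$. By the sparsification
lemma~\cite{IPZ} and the standard linear size reduction from
3-SAT~\cite{Sc}, the hypothesis implies that no randomized algorithm
decides 1-in-3 SAT in time $2^{o(m)}$.

\subsection{Outline of the algorithm and of the reduction; Proof of
Theorem~\ref{thm:main}}

Both parts are proved for the bilinear program
\[
  \omega^*(P)=\max_{u,v\in Z(P)}\omega(u,v),\quad\text{where}\quad
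  Z(P)=\Big\{u:\ \max_{x\in P}u^\T x-\min_{x\in P}u^\T x\le2\Big\}.
\]
In Section~\ref{sec:bilinear} we show that
\begin{equation}\label{eq:compare}
  \frac{1}{(4\log_2(2n+1)+6)\,\omega^*(P)}\le\cEHZ(P)\le\frac{4}{\omega^*(P)}.
\end{equation}

In Section~\ref{sec:sdp} we define a semidefinite program whose value
$\sdp(P)$ can be computed up to a factor of two in polynomial time, and
we prove
\begin{equation}\label{eq:gap}
  \omega^*(P)\le\sdp(P)\le 3\,\big(2\ln(2n+1)\big)^{1/3}\,n^{2/3}\,\omega^*(P).
\end{equation}
Part (a) follows from~\eqref{eq:compare} and~\eqref{eq:gap}. Computing
$\omega^*(P)$ is a containment problem for two convex bodies. For general
bodies given by oracles the optimal factor for containment has order
$n/\log n$, see~\cite{ERRS}. Our gain comes from the list of facets.

For part (b) fix $0<\varepsilon<1/100$. In
Sections~\ref{sec:game}--\ref{sec:polytope} we transform an instance of
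1-in-3 SAT of size $m$, in randomized time $2^{O(m/\log m)}$, into a
Lagrangian product $P\subseteq\R^{2n}$. Here $n=5N^3$ and $N\ge m$ is
polynomial in $m$. For large $m$, with probability at least $0.9$,
\begin{equation}\label{eq:reduction}
\begin{aligned}
  \omega^*(P)&\ge 1/(2N) &&\text{if the instance is solvable},\\
  \omega^*(P)&=O(N^{-3+3\varepsilon}) &&\text{otherwise}.
\end{aligned}
\end{equation}

The set $Z(P)$ is a union of zonotopes, see~\eqref{eq:zonotopes}. So the
upper bound in~\eqref{eq:reduction} has to survive arbitrary sign
changes of the facet normals, and we can impose only $O(n)$ linear
equations on their weights. We proceed in three steps. In
Section~\ref{sec:game} we encode the instance by local pieces of a
polynomial, of which very few pairs are consistent if there is no
solution. In Section~\ref{sec:kernel} we express consistency of two
pieces, up to an error $N^{-2}$, as an inner product of short vectors.
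This rests on a count of the linear subspaces of a variety over a finite
field. In Section~\ref{sec:polytope} we take $N$ copies of these
vectors, project each copy to dimension $N^2$, and couple the copies by
$O(N^3)$ equations which keep the projection errors from adding up.

By~\eqref{eq:compare} and~\eqref{eq:reduction} the capacity is at most
$8N$ in the first case and at least $N^{3-4\varepsilon}$ in the second.
An approximation within the factor
$O(n^{2/3-2\varepsilon})=O(N^{2-6\varepsilon})$ separates the two cases.
If it could be found in polynomial time, we could decide 1-in-3 SAT in
time $2^{o(m)}$. Since $\varepsilon$ is arbitrarily small, this proves
part~(b). \hfill$\Box$

\section{From the EHZ capacity to a bilinear program}
\label{sec:bilinear}

Let $f_i(x)=c_i-b_i^\T x$. These functions are nonnegative on $P$, and
$\beta\ge0$ lies in $\Lambda$ if and only if $\sum_i\beta_if_i=1$
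identically. We have
\begin{equation}\label{eq:zonotopes}
  Z(P)=\Big\{\sum_i\lambda_ib_i:\ |\lambda_i|\le\beta_i
  \text{ for all $i$, for some }\beta\in\Lambda\Big\}.
\end{equation}
Indeed, if $|\lambda_i|\le\beta_i$, then $\sum_i\lambda_if_i$ takes values
in $[-1,1]$ on $P$. Conversely, let $0\ne u\in Z(P)$. Linear programming
duality gives $\lambda^\pm\ge0$ with $B^\T\lambda^\pm=\pm u$ and
$0<c^\T(\lambda^++\lambda^-)\le2$. Take
$\lambda=(\lambda^+-\lambda^-)/2$, and let $\beta$ be the multiple of
$\lambda^++\lambda^-$ which lies in $\Lambda$. This argument allows
redundant inequalities; we only discard zero rows of $B$.

The upper bound in the next lemma is due to Gluskin,
Ostrover~\cite{GO}. The lower bound is analogous to the comparison of
acyclic subgraphs with the cut norm by Charikar, Makarychev,
Makarychev~\cite{CMM}.

\begin{lemma}
Inequality~\eqref{eq:compare} holds, and its upper bound holds for
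every normalized symplectic capacity.
\end{lemma}

\begin{proof}
Let $u,v$ attain $\omega^*=\omega^*(P)$. Then $u^\T x$ and
$v^\T x/\omega^*$ are a conjugate pair in a linear symplectic coordinate
system. So $P$ lies in a symplectic cylinder over a rectangle of area
$4/\omega^*$.

For the lower bound we remove redundant inequalities and move the
centroid of $P$ to the origin. Then $-P\subseteq 2nP$, so $c_i>0$ and
$b_i/c_i\in(2n+1)Z(P)$. Let $\sigma,\beta$ be optimal in~\eqref{eq:HK}.
Cut $[0,1]$ into consecutive intervals of lengths
$\beta_{\sigma(i)}c_{\sigma(i)}$, and put
$b(\tau)=b_{\sigma(i)}/c_{\sigma(i)}$ on the $i$-th one. Write
$b(I)=\int_Ib(\tau)\,d\tau$, and let $I^-$, $I^+$ be the left and right
half of an interval $I$. The maximum in~\eqref{eq:HK} equals
\[
  \iint_{\tau'<\tau}\omega(b(\tau),b(\tau'))\,d\tau'd\tau
  =\sum_{h\ge0}\ \sum_{I\text{ dyadic of length }2^{-h}}
  \omega(b(I^+),b(I^-)).
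\]
With independent random signs $\epsilon_I$ the inner sum is
$\E\,\omega\big(\sum_I\epsilon_Ib(I^+),\sum_I\epsilon_Ib(I^-)\big)$.
By~\eqref{eq:zonotopes} this is at most $\omega^*$. Estimating term by
term, it is also at most $2^{-h}(2n+1)^2\omega^*$. Hence the total is at
most $(2\log_2(2n+1)+3)\,\omega^*$.
\end{proof}

\section{A semidefinite relaxation}
\label{sec:sdp}

Write $Z=Z(P)$. Let $\mathcal Q$ be the set of symmetric matrices of the
form
\[
  \Sigma=\sum_{i=1}^kb_iy_i^\T,\quad\text{where }
  \beta\in\Lambda\text{ and }y_i\in\beta_iZ .
\]
By~\eqref{eq:zonotopes}, the condition $y_i\in\beta_iZ$ says that
$y_i=B^\T\lambda^i$ for vectors $-\beta^i\le\lambda^i\le\beta^i$ with
$B^\T\beta^i=0$ and $c^\T\beta^i=\beta_i$. So $\mathcal Q$ is the
projection of a polytope with a description of polynomial size. If
$u=\sum_i\lambda_ib_i\in Z$, then the choice $y_i=\pm\lambda_iu$ shows
that $\pm uu^\T\in\mathcal Q$. Define
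\[
  \sdp(P)=\max\left\{\operatorname{tr}(J^\T Y):\
  \begin{bmatrix}\Sigma&Y\\Y^\T&\Sigma\end{bmatrix}\succeq0,\
  \Sigma\in\mathcal Q\right\}.
\]
The set $Z$ lies between two balls around the origin whose radii have
polynomial encoding length. Hence so does $\mathcal Q$, and the feasible
region lies between two such balls around a point $(\delta I_{2n},0)$.
It has a polynomial time separation oracle. So the ellipsoid
method~\cite{GLS} computes $\sdp(P)$ up to a factor of two in polynomial
time.

\begin{proposition}
Inequality~\eqref{eq:gap} holds.
\end{proposition}

\begin{proof}
For $u,v\in Z$ the pair $\Sigma=(uu^\T+vv^\T)/2$, $Y=(uv^\T-vu^\T)/2$ is
feasible and has value $\omega(u,v)$. This gives the lower bound.

Now let $(\Sigma,Y)$ be feasible. By a perturbation we may assume that
$\Sigma$ is positive definite. Write $\Sigma=SS^\T$ so that $S^\T JS$ is
block diagonal with blocks
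$\alpha_j\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$,
where $\alpha_1\ge\cdots\ge\alpha_n>0$. The matrix $S^{-1}YS^{-\T}$ has
operator norm at most one, and so
\begin{equation}\label{eq:trace}
  \operatorname{tr}(J^\T Y)\le2(\alpha_1+\cdots+\alpha_n).
\end{equation}
Let $h$ be the support function of $Z$. By~\eqref{eq:zonotopes},
\[
  |S^\T x|^2=\sum_i(b_i^\T x)(y_i^\T x)
  \le h(x)\sum_i\beta_i|b_i^\T x|\le h(x)^2 .
\]
Thus $S$ maps the Euclidean unit ball into $Z$.

Fix $r\in[n]$. Let $S_r$ consist of the first $2r$ columns of $S$, let
$g\in\R^{2r}$ be a standard Gaussian vector, and let $\|\cdot\|$ be the
norm with unit ball $Z$. We bound
\[
  w=\E\|S_rg\|=\E\max_{x\in P}\,(S_rg)^\T x
\]
from both sides.

Rotating each coordinate pair of $g$ by a right angle gives a standard
Gaussian vector $g'$ with
\[
  \alpha_r|g|^2\le\omega(S_rg,S_rg')\le\omega^*\|S_rg\|\,\|S_rg'\|.
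\]
Take square roots and expectations. The Cauchy-Schwarz inequality and
$(\E|g|)^2\ge r$ give
\begin{equation}\label{eq:wlow}
  r\alpha_r\le\omega^*w^2 .
\end{equation}

Next write $y_i=\beta_iSm_i$ with $Sm_i\in Z$, and let $\bar m_i$ consist
of the first $2r$ coordinates of $m_i$. From
$SS^\T=\sum_i\beta_ib_im_i^\T S^\T$ we get
$S_r=\sum_i\beta_ib_i\bar m_i^\T$. Moreover,
\[
  \alpha_r|\bar m_i|\le|S^\T JSm_i|
  =\max_{|\theta|\le1}\omega(S\theta,Sm_i)\le\omega^*.
\]
Let $x(g)\in P$ maximize $(S_rg)^\T x$ and put $M=\E[x(g)g^\T]$. Then
\[
  w=\operatorname{tr}(S_r^\T M)=\sum_i\beta_i\,b_i^\T M\bar m_i
  \le\frac{\omega^*}{\alpha_r}\sum_i\beta_i|M^\T b_i|.
\]
The last sum is linear in $\beta$. To bound it we may therefore replace
$\beta$ by a vertex of $\Lambda$, which has at most $2n+1$ nonzero
entries. Since $M^\T b_i=-\E[f_i(x(g))\,g]$, there are unit vectors
$\theta_i$ with
\[
  \sum_i\beta_i|M^\T b_i|
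  =\E\sum_i\beta_if_i(x(g))\,\theta_i^\T g
  \le\E\max_{i:\,\beta_i>0}\theta_i^\T g\le\sqrt{2\ln(2n+1)}.
\]
Here we used that the numbers $\beta_if_i(x(g))$ are nonnegative and sum
to one. So $\alpha_rw\le\omega^*\sqrt{2\ln(2n+1)}$. Together
with~\eqref{eq:wlow} this yields
\[
  \alpha_r\le\big(2\ln(2n+1)\big)^{1/3}r^{-1/3}\,\omega^*.
\]
Now sum over $r$ and use~\eqref{eq:trace}.
\end{proof}

\section{From 1-in-3 SAT to a consistency game}
\label{sec:game}

The notation in the rest of the paper is independent of
Section~\ref{sec:sdp}. Given $\varepsilon$, we fix the constants
\begin{gather*}
  \ell=\lceil10/\varepsilon\rceil,\qquad r=2\ell+1,\qquad
  s=\lceil100/\varepsilon\rceil,\\
  l_0=s+C_s,\qquad \nu=2\lceil4l_0/\varepsilon\rceil,\qquad t=8r\nu,
\end{gather*}
where $C_s$ comes from Lemma~\ref{lem:subspaces}. Last, we choose a large
constant $A$ and a prime $q\in[m^A,2m^A]$. Put $\F=\F_q$, $N=q^\nu$ and
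$\rho=N^\varepsilon$. Then
\begin{equation}\label{eq:parameters}
  q^{8l_0}\le\rho\quad\text{and}\quad q^{C_s-sl_0}\le N^{-2}.
\end{equation}
We always assume that $m$ is large. We shall meet finitely many
quantities bounded by $m^{O(1)}$ with an exponent independent of $A$. We
take $A$ so large that all of them are smaller than $q$.

\subsection{Views and labels}

We use a one-round sum check, as in Aaronson, Wigderson~\cite{AW}. Let
$e=\lceil\log^2m\rceil$, $\Gamma=[e]^t\subseteq\F^t$ and
$m_0=\lceil m/e^t\rceil$. After adding dummy variables, we arrange the
variables of the instance in blocks $z_g\in\F^{m_0}$, $g\in\Gamma$. We
add the equation $z^2-z=0$ for every variable $z$. By Lagrange
interpolation each equation can be written as
\[
  \sum_{g\in\Gamma}\Psi_i(g,z_g)=0,
\]
where the polynomial $\Psi_i(y,z)$ has degree at most $te$ in $y\in\F^t$
and at most two in $z\in\F^{m_0}$. We also include the $m_0$
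\emph{auxiliary} polynomials $z^{(u)}\prod_{l=1}^e(y_1-l)$, where
$z^{(u)}$ runs through the coordinates of $z$. Their equations hold
trivially. There are at most $4m$ polynomials $\Psi_i$. Choose distinct
monomials $x^{\gamma_i}$ in $x\in\F^t$ of degree at most
$d_1=t\lceil(4m)^{1/t}\rceil$, and put
\[
  \Psi(x,y,z)=\sum_ix^{\gamma_i}\Psi_i(y,z),\qquad d=d_1+3te .
\]

Choose independent uniformly random linear forms $\varphi_j$ on $\F^t$
for $j\in[N^2]$. We call the indices $j$ \emph{views}. Put
\[
  H_j=\ker\varphi_j,\qquad X_j=(H_j\times\F^t)\cup(\F^t\times H_j),\qquad
  X_T=\bigcap_{j\in T}X_j .
\]
A \emph{label} of the view $j$ is a function $a\colon X_j\to\F$ with the
following two properties.
\begin{enumerate}
\item On $\F^t\times H_j$ we have $a(x,y)=\Psi(x,y,R(y))$ for a
polynomial map $R\colon H_j\to\F^{m_0}$ of degree at most $te$.
\item On $H_j\times\F^t$ the function $a$ is a polynomial of degree at
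most $d_1$ in $x$ and at most $3te$ in $y$, and
$\sum_{g\in\Gamma}a(x,g)=0$ for all $x\in H_j$.
\end{enumerate}
If $\varphi_j\neq0$, then a label is described by at most
\[
  m_0(te+1)^{t-1}+(d_1+1)^{t-1}(3te+1)^t=O(m/\log^2m)
\]
field elements. So we can list all labels in time $2^{O(m/\log m)}$. (In
the unlikely event that some $\varphi_j$ is zero we abort.)

Two labels are \emph{consistent} if they agree on the intersection of
their domains. If the instance has a solution, then we interpolate it by
a map $R$ with $R(g)=z_g$. The restrictions of $\Psi(x,y,R(y))$ are then
pairwise consistent labels of all views. In particular we may assume
that every view has a label, as otherwise we know that there is no
solution.

\begin{lemma}\label{lem:generic}
Let $\kappa=(d+1)^{2t}$. With probability $1-o(1)$ any three of the forms
$\varphi_j$ are linearly independent and the following holds. Let $C$ be
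a set of at most $r$ views, and let $a,a'$ be labels of views in $C$ which
differ on $X_C$. Then there is a set $K(a,a',C)$ of at most $r\kappa$
views outside $C$ which meets every set $T\supseteq C$ such that
$|T|\le r$ and $a=a'$ on $X_T$.
\end{lemma}

\begin{proof}
The first claim fails with probability $O(N^6q^{2-t})=o(1)$.

The set $X_C$ is a union of at most $2^r$ subspaces $U_1\times U_2$ with
$\dim U_1\ge t-r$. On each of them $a-a'$ is a polynomial of degree at
most $d$. Fix $C$, the forms indexed by $C$, one of these subspaces, and a
nonzero polynomial $f$ of degree at most $d$ on it. Let
$T_1,\ldots,T_\kappa$ be pairwise disjoint sets of at most $r$ views
outside $C$. Restrict $f$ successively to $\varphi_j(x)=0$ for $j\in T_i$.
A nonzero polynomial becomes zero only if $\varphi_j$ restricts to one of
its at most $dq$ linear factors. So $f$ vanishes on
$(U_1\times U_2)\cap X_{T_i}$ with probability at most
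$rdq^{1+2r-t}\le q^{2+2r-t}$, independently for different $i$. There are
at most $q^\kappa$ polynomials $f$ and at most $(N^2+1)^{2r\kappa}$
choices of $C,T_1,\ldots,T_\kappa$. The probability that for some choice
$f$ vanishes on all $\kappa$ sets is at most
\[
  2^rq^{\kappa(3+2r-t+2r(2\nu+1))}=o(1).
\]
Suppose that this does not happen. Take a maximal family of pairwise
disjoint sets $T_i$ of at most $r$ views outside $C$ with $a=a'$ on
$X_{C\cup T_i}$. It has fewer than $\kappa$ members, and its union serves
as $K(a,a',C)$.
\end{proof}

From now on we assume the conclusions of Lemma~\ref{lem:generic}.

\begin{lemma}\label{lem:clique}
If $d+1$ labels of distinct views are pairwise consistent, then the
instance is solvable.
\end{lemma}

\begin{proof}
Say the labels are $a_1,\ldots,a_{d+1}$, of the views $1,\ldots,d+1$, with
maps $R_1,\ldots,R_{d+1}$. Comparing the coefficients of the monomials
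attached to the auxiliary polynomials shows that $R_i=R_j$ on
$H_i\cap H_j$.

We construct a common extension $R$ of degree at most $te$ by induction.
Suppose that $R$ extends $R_1,\ldots,R_{j-1}$. Then $R_j-R$ vanishes on
$j-1$ distinct hyperplanes of $H_j$. So on $H_j$ it equals
$\varphi_1\cdots\varphi_{j-1}Q$, where $Q=0$ or $\deg Q\le te-j+1$. Extend
$Q$ to $\F^t$ and add this product to $R$.

Let $F(x,y)=\Psi(x,y,R(y))$. On $H_j\times\F^t$ the polynomial $a_j-F$
vanishes on the $d+1$ hyperplanes $H_j\times H_i$, so it is zero. Hence
$\sum_{g\in\Gamma}F(x,g)$ vanishes on $H_1,\ldots,H_{d+1}$, so it is zero
as well. Its coefficients show that $z_g=R(g)$ is a solution.
\end{proof}

\subsection{Counting consistent pairs}

The next proposition is a weighted agreement theorem. Its proof builds
on the transitivity argument of Raz, Safra~\cite{RS} and on the counting
of long walks by Dinur, Manurangsi~\cite{DM}, who proved almost linear
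hardness for dense games.

\begin{proposition}\label{prop:agreement}
Suppose that the instance has no solution. Let $\mathcal S$ be a set of
at most $N^4$ labels and let $\pi\colon\mathcal S\to\R_+$. Let
$W\colon\mathcal S\times\mathcal S\to\R_+$ be symmetric and supported on
consistent pairs of labels of distinct views. Assume that
\[
  \sum_{b\text{ of view }j}W(a,b)\le\pi(a)
  \quad\text{for all $a\in\mathcal S$ and all views $j$.}
\]
Then $\sum_{a,b}W(a,b)\le\rho\sum_a\pi(a)$.
\end{proposition}

\begin{proof}
Suppose not. Repeatedly delete a label $a$ with
$\sum_bW(a,b)\le\rho\pi(a)/2$. Such a deletion lowers the total weight by
at most $\rho\pi(a)$, so a nonempty weighted graph remains. From any label
the random walk on this graph moves to a given view with probability at
most $2/\rho$. Let $\sigma$ be the stationary distribution proportional
to the weighted degrees.

Make $d+1$ independent moves from one label $b$. With probability at
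least $1/2$ they reach distinct views, and then two of the labels reached
are inconsistent by Lemma~\ref{lem:clique}. So two independent moves from
$b$ reach inconsistent labels with probability at least
$\theta=(d+1)^{-2}$.

For inconsistent $a,a'$ let $W'(a,b,a')$ be the probability that a
stationary walk of length two is $(a,b,a')$. These weights are symmetric
in $a,a'$ and sum to at least $\theta$. Whenever the triples starting at
some $a$ have total weight at most $\theta\sigma(a)/4$, delete all triples
starting or ending at $a$. This removes weight at most $\theta/2$
altogether. The remaining weights define a reversible Markov chain whose
\emph{steps} are triples. We say that the step $(a,b,a')$ \emph{hits} the
views of $b$ and $a'$. The triples which start at $a$ and hit a given view
have weight at most $4\sigma(a)/\rho$. So from any state the next step hits
a given view with probability at most $\tau=16/(\theta\rho)$.

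Run the stationary chain for $\ell$ steps. This gives labels
$a_0,b_1,a_1,\ldots,b_\ell,a_\ell$, of which consecutive ones are
consistent. Let $T$ be the set of their views, so $|T|\le r$, and let
$j_i$ be the view of $b_i$. Then $a_0=a_\ell$ on $X_T$. We claim that with
probability at least $1/2$
\begin{equation}\label{eq:essential}
  a_0\text{ and }a_\ell\text{ are defined and differ on }
  X_{T\setminus\{j_i\}}\text{ for every }i\in[\ell].
\end{equation}
To see this, condition on the $i$-th step and let $C$ consist of the views
of $a_{i-1}$ and $a_i$. Note that $j_i\notin C$. Read the later steps
forwards and the earlier steps backwards. By reversibility, with
probability at least $1-\ell(r\kappa+1)\tau$ none of them hits
$K(a_{i-1},a_i,C)\cup\{j_i\}$. In that case, on $X_{T\setminus\{j_i\}}$ we
have $a_0=a_{i-1}$ and $a_i=a_\ell$, while $a_{i-1}\ne a_i$ there by
Lemma~\ref{lem:generic}. The claim follows because
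$\ell^2(r\kappa+1)\tau\le1/2$.

For two labels $a,a'$ we grow a tree of sets of views. Its root consists
of the views of $a$ and $a'$. If a node $C$ has $|C|<r$ and $a\ne a'$ on
$X_C$, then its children are the sets $C\cup\{j\}$ with $j\in K(a,a',C)$.
Let $K^*(a,a')$ be the set of all views added in this way. It has at most
$r(r\kappa)^r$ elements. Since $a_0=a_\ell$ on $X_T$, we can descend in the
tree of $a_0,a_\ell$ through subsets of $T$ until we reach a node $C$ with
$a_0=a_\ell$ on $X_C$. If~\eqref{eq:essential} holds, then $C$ contains
every $j_i$. Moreover, on the event just constructed no $j_i$ lies in the
root. So with probability at least $1/2$ all $\ell$ steps hit
$K^*(a_0,a_\ell)$.

For fixed $a_0$ and a fixed label $a$, all steps hit $K^*(a_0,a)$ with
probability at most $(r(r\kappa)^r\tau)^\ell\le(q/\rho)^\ell$. Summing
over $a\in\mathcal S$ gives
$1/2\le N^4\rho^{-\ell/2}\le1/N$, a contradiction.
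\end{proof}

\section{Testing consistency by inner products}
\label{sec:kernel}

To compare two polynomials we restrict them to the span of $l$ random
vectors. A single test of this kind is not accurate enough for us. We
combine several values of $l$ with signs, so that the main error terms
cancel. The coefficients come from
\[
  \chi(X)=\sum_{l=l_0}^{l_0+s-1}\chi_lX^l
  =X^{l_0}\prod_{i=1}^{s-1}\frac{X-q^{-i}}{1-q^{-i}}.
\]
Note that $\chi(1)=1$ and $\sum_l|\chi_l|\le3^s$. For a polynomial $f$ on
an $\F$-vector space $E$ let $p_l(f)$ be the probability that $f$
vanishes on the span of $l$ independent uniform vectors of $E$.

\begin{example}
If $f=0$, then $\sum_l\chi_lp_l(f)=1$. If $f$ is a product of two
independent linear forms, then $p_l(f)=2q^{-l}-q^{-2l}$, and so
$\sum_l\chi_lp_l(f)=2\chi(q^{-1})-\chi(q^{-2})=0$.
\end{example}

\begin{lemma}\label{lem:subspaces}
For every $s\ge2$ there is a positive integer $C_s$, depending only on
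$s$, with the following property. Let $l_0\ge s$, let $f\ne0$ have degree
at most $d$, where $d\ge2$, and let $q\ge d^{A_0}$, where $A_0$ depends
only on $s$, $l_0$ and $\dim E$. Then
\[
  \Big|\sum_l\chi_l\,p_l(f)\Big|\le q^{C_s-sl_0}.
\]
\end{lemma}

\begin{proof}
Bars denote extension of scalars to the algebraic closure. The degree of a
closed subset of $\bar E$ is the sum of the degrees of its irreducible
components. We use three standard facts; see~\cite{He,CM}. An irreducible
variety of degree $D$ is the zero set of polynomials of degree at most
$D$. A zero set of polynomials of degree at most $D$ has degree at most
$D^{\dim E}$. A variety $Y\subseteq\bar E$ has at most
$\deg(Y)\,q^{\dim Y}$ points in $E$.

Call a subspace $U\subseteq E$ \emph{null} if $f$ vanishes on it. Let
$V\subsetneq\bar E$ be the cone of common zeros of the homogeneous
components of $f$. As $q>d$, a subspace $U$ is null if and only if
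$\bar U\subseteq V$. Let $\mathcal L$ be the set of maximal null subspaces
which have codimension less than $s$.

\smallskip

\emph{Step 1: A descent.} Let $U$ be null. Start with an irreducible
component $Y$ of $V$ containing $\bar U$. Stop if $Y$ is a linear
subspace or $\codim Y\ge s$. Otherwise the linear subspace
$Y_0=\{v:Y+\bar\F v\subseteq Y\}$ is properly contained in the cone $Y$.
If $U\subseteq Y_0$, replace $Y$ by $Y_0$. If not, pick
$v\in U\setminus Y_0$. The set $\{y:y+\bar\F v\subseteq Y\}$ is a proper
closed subcone of $Y$ containing $\bar U$, and it is defined by
polynomials of degree at most $\deg Y$. Replace $Y$ by one of its
irreducible components containing $\bar U$, and repeat.

The codimension grows in each round, so fewer than $s$ vectors are
picked. For $\mathbf v\in E^s$ let $\mathcal Y(\mathbf v)$ be the set of
final cones of all descents, for all $U$, which pick only entries of
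$\mathbf v$. By the facts above, the number of these cones and their
degrees are at most $d^{O(1)}$, with an exponent depending on $s$ and
$\dim E$.

\smallskip

\emph{Step 2: $|\mathcal L|\le q^{s^2}$.} Let $L\in\mathcal L$ and let
$\mathbf v$ be uniform in $L^s$. A uniform vector of $L$ lies in a given
proper subspace of $L$ with probability at most $1/q$. So with probability
at least $1/2$ the descent for $L$ can be carried out with the entries of
$\mathbf v$. Its final cone $Y$ contains $\bar L$, so it is linear, and
$Y\cap E=L$ by maximality. Thus a uniform $\mathbf v\in E^s$ has a member
$Y\in\mathcal Y(\mathbf v)$ with $Y\cap E=L$ with probability at least
$q^{-s(s-1)}/2$. Summing over $L$ gives
$|\mathcal L|\le d^{O(1)}q^{s(s-1)}\le q^{s^2}$.

\smallskip

\emph{Step 3: The other null subspaces.} Let $l_0\le l<l_0+s$ and let $U$
be the span of $l$ random vectors. Suppose that $U$ is null but lies in no
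member of $\mathcal L$. Run the descent, picking among these $l$ vectors.
The final cone $Y$ either has codimension at least $s$, or it is linear
and the null subspace $Y\cap E\supseteq U$ has codimension at least $s$.
In both cases $Y$ contains at most a fraction $d^{O(1)}q^{-s}$ of $E$.
It belongs to $\mathcal Y(\mathbf v)$ for some $s$ of the vectors, and it
contains the other $l-s$. So this event has probability at most
$l^sd^{O(l)}q^{-s(l-s)}\le q^{s^2+1-sl}$.

\smallskip

\emph{Step 4: Inclusion-exclusion.} Let $\mathcal I$ be the set of
subspaces of codimension less than $s$ which are intersections of one or
more members of $\mathcal L$. Each is an intersection of fewer than $s$
members, so $|\mathcal I|\le q^{s^3}$. Define integers $\gamma_I$
recursively by $\sum_{I'\in\mathcal I,\,I'\supseteq I}\gamma_{I'}=1$ for
$I\in\mathcal I$. Induction on the codimension gives
$|\gamma_I|\le(|\mathcal I|+1)^s$.

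The sum $\sum_{I\supseteq U}\gamma_I$ is $0$ if $U$ lies in no member of
$\mathcal L$. Otherwise it is $1$, unless the intersection of all members
containing $U$ has codimension at least $s$. In this exceptional case $U$
lies in an intersection of at most $s$ members which has codimension at
least $s$. That has probability at most $q^{s^3-sl}$. Together with
Step~3 we obtain
\[
  \Big|p_l(f)-\sum_{I\in\mathcal I}\gamma_I\,q^{-l\codim I}\Big|
  \le q^{C-sl},
\]
where $C$ depends only on $s$. Multiply by $\chi_l$ and sum over $l$. The
main terms cancel, since $1\le\codim I<s$ implies
$\chi(q^{-\codim I})=0$.
\end{proof}

\begin{proposition}\label{prop:kernel}
In time $2^{O(m/\log m)}$ one can compute rational vectors $h(a)$, $h'(a)$
for all labels $a$, of squared norm at most $\rho$, with the following
property. If $a,b$ are labels of distinct views, then $h(a)^\T h'(b)=1$
if they are consistent, and $|h(a)^\T h'(b)|\le N^{-2}$ otherwise.
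\end{proposition}

\begin{proof}
Let $f$ be a polynomial of degree at most $d$ on a linear hyperplane
$U\subseteq\F^{2t}$. We define vectors $\psi(f)$ and $\psi'(f)$. Their
coordinates are indexed by a tuple $(v_1,\ldots,v_l)$ of vectors in
$\F^{2t}$, with $l_0\le l<l_0+s$, together with a function on its span.
If all $v_i$ lie in $U$ and the function is the restriction of $f$, then
the entries are $q^{-l(t-1)}$ and $\chi_lq^{-l(t-1)}$, respectively. All
other entries are zero. Both squared norms are at most
$9^s\sum_lq^l\le q^{2l_0}$. If $\tilde f$ is such a polynomial on a
hyperplane $\tilde U\ne U$, then $U\cap\tilde U$ has $q^{2t-2}$ points,
and so
\[
  \psi(f)^\T\psi'(\tilde f)
  =\sum_l\chi_l\,p_l\big((f-\tilde f)|_{U\cap\tilde U}\big).
\]
This is $1$ if $f=\tilde f$ on $U\cap\tilde U$. Otherwise its absolute
value is at most $N^{-2}$, by Lemma~\ref{lem:subspaces}
and~\eqref{eq:parameters}.

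Let $a^1,a^2$ be the restrictions of a label $a$ to the two hyperplanes
which form its domain, and put
\begin{align*}
  h(a)&=\psi(a^1)\otimes\psi(a^1)\otimes\psi(a^2)\otimes\psi(a^2),\\
  h'(a)&=\psi'(a^1)\otimes\psi'(a^2)\otimes\psi'(a^1)\otimes\psi'(a^2).
\end{align*}
The squared norms are at most $q^{8l_0}\le\rho$. The inner product
$h(a)^\T h'(b)$ is the product of the four tests on the four subspaces
which make up the common domain of $a$ and $b$. Each vector has
$m^{O(1)}$ nonzero entries, and we keep only the coordinates which occur.
\end{proof}

\section{Building the polytope}
\label{sec:polytope}

We reduce the dimension with the matrix deviation inequality of Liaw,
Mehrabian, Plan, Vershynin~\cite[Theorem 1.1]{LMPV}. Combined with the
usual bound for a maximum of Gaussians and with Markov's inequality, it
gives the following. Let $X$ be the absolute convex hull of at most $2^m$
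vectors of norm at most $R$. Let $G$ be a matrix with $D$ rows and
independent uniform entries $\pm D^{-1/2}$. Then, with probability at
least $0.99$,
\begin{equation}\label{eq:deviation}
  \big|\,|G\xi|-|\xi|\,\big|=O\big(R\sqrt{m/D}\big)
  \quad\text{for all }\xi\in X.
\end{equation}

\subsection{The coupling equations}

We call the views $i\in[N]$ and their labels \emph{outer}. Let $\mu$ be a
real vector indexed by the outer labels, and let $\mu_i$ be its part
belonging to the view $i$. For distinct outer views $i,i'$ and a function
$f$ on $X_i\cap X_{i'}$, let $\mu_{ii'}(f)$ be the total weight of the
labels of view $i$ which restrict to $f$. Define the linear map
\[
  \Delta\mu=(\mu_{ii'}-\mu_{i'i})_{i<i'},
\]
again keeping only the coordinates which occur. Its columns have norm at
most $\sqrt N$. Let $G'$ be a random matrix as above with $N^3$ rows. Its
entries are rational because $\nu$ is even. By~\eqref{eq:deviation} with
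$R=2N^{3/2}$ we may assume that
\begin{equation}\label{eq:sketch}
  |\Delta\mu|\le|G'\Delta\mu|+O(\sqrt m)
  \quad\text{whenever }\|\mu\|_1\le2N .
\end{equation}

If the instance is solvable, there is a $\mu$ with $\Delta\mu=0$ such
that every $\mu_i$ is a standard basis vector. Then $\sum_i|\mu_i|=N$.
Otherwise this sum has to be much smaller.

\begin{lemma}\label{lem:coupling}
Suppose that the instance has no solution. Let $\mu\ge0$ satisfy
$\|\mu_i\|_1\le2$ for all $i$ and $|G'\Delta\mu|\le1$. Then
$\sum_{i=1}^N|\mu_i|\le3\rho$.
\end{lemma}

\begin{proof}
The nonnegative vectors with the same values of $\|\mu_i\|_1$ and
$G'\Delta\mu$ form a polytope, and $\sum_i|\mu_i|$ is convex. So we may
assume that $\mu$ is a vertex. Then its support $\mathcal S$ has at most
$N^3+N$ elements.

Let $a,b\in\mathcal S$ be consistent labels of distinct views $i,i'$, with
common restriction $f$. Put
\[
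  W(a,b)=\frac{\mu(a)\mu(b)}{\max\{\mu_{ii'}(f),\mu_{i'i}(f)\}}.
\]
Proposition~\ref{prop:agreement} applies with $\pi=\mu$. It gives
\[
  \sum_{i\ne i'}o_{ii'}\le2N\rho,\quad\text{where}\quad
  o_{ii'}=\sum_f\min\{\mu_{ii'}(f),\mu_{i'i}(f)\}.
\]
Since $\mu\ge0$, we have
$|\mu_i|\le|\mu_{ii'}|\le o_{ii'}+|\mu_{ii'}-\mu_{i'i}|$. Summing over
ordered pairs and applying the Cauchy-Schwarz inequality yields
\[
  (N-1)\sum_i|\mu_i|\le2N\rho+\sqrt2\,N|\Delta\mu| .
\]
The claim follows from~\eqref{eq:sketch}.
\end{proof}

\subsection{The inequalities}

In what follows $a$ runs through the outer labels and $b$ through all
labels. Standard basis vectors are denoted by $e_a$, $e_i$ and
$e_{(i,j)}$. Let $X$ be the absolute convex hull of all vectors
$e_a\otimes h(b)$ and $e_a\otimes h'(b)$. Let $G$ be a random matrix with
$N^2$ rows. By~\eqref{eq:deviation} we may assume that $G$ changes the
norm of each vector in $4X$ by at most $\rho/N$. Applying this to
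$\xi\pm\xi'$ gives
\begin{equation}\label{eq:polarization}
  \big|(G\xi)^\T G\xi'-\xi^\T\xi'\big|
  \le\frac{\rho}{N}\big(|\xi|+|\xi'|\big)+\frac{\rho^2}{N^2}
  \quad\text{for }\xi,\xi'\in2X .
\end{equation}

For $a$ of view $i\in[N]$ and $b$ of view $j\in[N^2]$ define
\begin{align*}
  u_{ab}&=e_i\otimes G\big(e_a\otimes h(b)\big)\in\R^{N^3},\\
  v_{ab}&=e_i\otimes G\big(e_a\otimes h'(b)\big)\in\R^{N^3},\\
  w_{ab}&=\big(e_{(i,j)}-N^{-3}\mathbf 1,\ G'\Delta e_a\big)\in\R^{2N^3},
\end{align*}
where $\mathbf 1$ is the all-ones vector. Let $M_0$ be the least integer
bounding the norms of all $(u_{ab},w_{ab})$ and $(v_{ab},w_{ab})$, and let
$M=N^3(2M_0+1)$. Put $n=5N^3$. Write the points of $\R^n$ as $(x,y,z)$
with $x\in\R^{N^3}$ and $y,z\in\R^{2N^3}$, and define
\begin{align*}
  P_1&=\{(x,y,z)\in[-M,M]^n:\ \pm u_{ab}^\T x+w_{ab}^\T y\le1
  \text{ for all }a,b\},\\
  P_2&=\{(x,y,z)\in[-M,M]^n:\ \pm v_{ab}^\T x+w_{ab}^\T z\le1
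  \text{ for all }a,b\}.
\end{align*}
The Lagrangian product $P=P_1\times P_2$ has the origin in its interior,
and its description is computed in time $2^{O(m/\log m)}$. The assumptions
we made on the $\varphi_j$, $G$ and $G'$ hold together with probability at
least $0.9$.

\begin{proposition}
Under these assumptions $P$ satisfies~\eqref{eq:reduction}.
\end{proposition}

\begin{proof}
Widths add under Cartesian products. So $Z(P)$ is the convex hull of
$Z(P_1)\times\{0\}$ and $\{0\}\times Z(P_2)$, and
\[
  \omega^*(P)=\max\{u^\T v:\ u\in Z(P_1),\ v\in Z(P_2)\}.
\]

Suppose first that the instance is solvable. Let $a_j$, $j\in[N^2]$, be
pairwise consistent labels. The average of $w_{a_ia_j}$ over
$(i,j)\in[N]\times[N^2]$ is zero. By~\eqref{eq:zonotopes}, the averages
$u$ of $(u_{a_ia_j},0,0)$ and $v$ of $(v_{a_ia_j},0,0)$ therefore lie in
$Z(P_1)$ and $Z(P_2)$. We have $u^\T v=N^{-2}\sum_i(G\xi_i)^\T G\xi_i'$,
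where
\[
  \xi_i=e_{a_i}\otimes N^{-2}\sum_jh(a_j),\qquad
  \xi_i'=e_{a_i}\otimes N^{-2}\sum_jh'(a_j).
\]
Proposition~\ref{prop:kernel} gives $\xi_i^\T\xi_i'\ge1-(1+\rho)/N^2$ and
$|\xi_i|,|\xi_i'|\le\sqrt\rho$. By~\eqref{eq:polarization} each of the $N$
summands is at least $1/2$. So $\omega^*(P)\ge1/(2N)$.

Now suppose that there is no solution. Let $u\in Z(P_1)$ and represent it
as in~\eqref{eq:zonotopes}. Let $\beta_{ab}$ be the total weight of the two
inequalities indexed by $(a,b)$. The inequalities of the cube have total
weight at most $1/M$. Hence
\[
  \sum_{a,b}\beta_{ab}\le1,\qquad
  \Big|\sum_{a,b}\beta_{ab}w_{ab}\Big|\le\frac1M\le N^{-3}.
\]
Moreover, $u$ is within distance $1/M$ of a vector
$(\sum\lambda_{ab}u_{ab},\ast,0)$ of norm at most $M_0$, where
$|\lambda_{ab}|\le\beta_{ab}$. In the same way $v\in Z(P_2)$ is within
distance $1/M$ of a vector $(\sum\lambda'_{ab}v_{ab},0,\ast)$, with weights
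$\beta'_{ab}$. By the choice of $M$,
\begin{equation}\label{eq:blocks}
  u^\T v\le N^{-2}\sum_{i=1}^N(G\xi_i)^\T G\xi_i'+N^{-3},
\end{equation}
where
\[
  \xi_i=N\sum_{a\text{ of view }i}\sum_b\lambda_{ab}\,e_a\otimes h(b),
  \qquad
  \xi_i'=N\sum_{a\text{ of view }i}\sum_b\lambda'_{ab}\,e_a\otimes h'(b).
\]

The first $N^3$ coordinates of $\sum\beta_{ab}w_{ab}$ show that, for every
pair of views $(i,j)$, the corresponding weights $N\beta_{ab}$ sum to at
most $2N^{-2}$. In particular $\xi_i\in2X$. The last $N^3$ coordinates then
show that $\mu(a)=N\sum_b\beta_{ab}$ satisfies the hypotheses of
Lemma~\ref{lem:coupling}. As the $e_a$ are orthonormal,
$|\xi_i|\le\sqrt\rho\,|\mu_i|$. The same applies to $\xi_i'$, and so
\begin{equation}\label{eq:norms}
  \sum_{i=1}^N\big(|\xi_i|+|\xi_i'|\big)\le6\rho^{3/2}.
\end{equation}

It remains to bound $\xi_i^\T\xi_i'$ for fixed $i$. Put
$\pi(b)=N\sum_{a\text{ of view }i}\beta_{ab}$ and define $\pi'$ likewise.
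Then
\[
  |\xi_i^\T\xi_i'|\le\sum_{b,b'}\pi(b)\pi'(b')\,|h(b)^\T h'(b')| .
\]
Both $\pi$ and $\pi'$ have mass at most $2N^{-2}$ on each view. By
bilinearity there are labels $b_j,b_j'$ of the views $j\in[N^2]$ such that
the right hand side is at most
\[
  4N^{-4}\sum_{j,j'}|h(b_j)^\T h'(b'_{j'})|.
\]
The terms with $j=j'$ contribute at most $\rho N^2$ to this sum. By
Proposition~\ref{prop:kernel} the inconsistent pairs with $j\ne j'$
contribute at most $N^2$. Finally, apply Proposition~\ref{prop:agreement}
to these at most $2N^2$ labels, with weight $1$ on consistent pairs of
distinct views and weight $2$ on each label. It shows that there are at
most $4\rho N^2$ consistent pairs with $j\ne j'$, each contributing $1$.
Hence $|\xi_i^\T\xi_i'|\le24\rho/N^2$.

Combining this with~\eqref{eq:polarization} and~\eqref{eq:norms}, we get
\[
  \sum_{i=1}^N(G\xi_i)^\T G\xi_i'\le\frac{24\rho+6\rho^{5/2}+\rho^2}{N}.
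\]
So~\eqref{eq:blocks} gives
$\omega^*(P)=O(\rho^3N^{-3})=O(N^{-3+3\varepsilon})$.
\end{proof}

\end{document}
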